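\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ovl}{\overline}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

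\title{Integral points on log rationally connected varieties: counter-examples and undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Harpaz conjectured that the Brauer--Manin obstruction is the only obstruction to the existence of $S$-integral points on split, simply connected, log rationally connected varieties. We disprove this conjecture for every totally real number field and every $S$. We show moreover that any Diophantine equation can be encoded in such a variety, with no Brauer--Manin obstruction, so that the existence of integral points is undecidable in this class. Over $\ZZ$ we give a counter-example of dimension $2$, and one of dimension $4$ which is also not explained by an obstruction at infinity: on another model of the same fourfold the integral points are Zariski dense, but thin. Finally, over every ring of $S$-integers we show that the Brauer--Manin obstruction is insufficient for a split, simply connected variety of log Kodaira dimension $0$.
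\end{abstract}

\tableofcontents

\section{Introduction}

Fix a number field $k$ and a finite set $S$ of places containing the archimedean ones, and write $\OO_S$ for the ring of $S$-integers. All $\OO_S$-schemes below are separated and of finite type. If $\X$ is such a scheme, with smooth generic fiber $X$, then $\X(\OO_S)$ is contained in the \textbf{integral Brauer--Manin set} of \cite{CTX09},
$$ \X(\A_{k,S})^{\Br(X)} = \Big(\prod_{v\in S}X(k_v)\times\prod_{v\notin S}\X(\OO_v)\Big)\cap X(\A_k)^{\Br(X)}. $$
A basic problem is to find geometric conditions on $X$ under which the non-emptiness of this set guarantees an integral point.

For proper $X$, Colliot-Th\'el\`ene's conjecture says that rational connectedness is such a condition. Its natural analogue for open varieties is \textbf{log rational connectedness}: two general geometric points should lie on the image of a map $\A^1\to X$. Examples in \cite{CTW12} show that one also needs to control the fundamental group and to exclude varieties like definite quadrics. For the latter purpose Harpaz \cite{Ha15} called a variety \textbf{split} if it has a simple normal crossing compactification in which every boundary stratum is defined over the ground field and has a rational point. He found a split log K3 surface over $\ZZ$ for which the Brauer--Manin obstruction is insufficient, and proposed that this never happens in the log rationally connected case.

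\begin{conj}[{\cite[\S 1]{Ha15}}]\label{c:harpaz}
Suppose that $\X$ is smooth over $\OO_S$, and that $X$ is geometrically simply connected, log rationally connected, and split over $k_v$ for some $v\in S$. Then $\X(\OO_S)$ is non-empty as soon as $\X(\A_{k,S})^{\Br(X)}$ is.
\end{conj}

The purpose of this paper is to show that Conjecture~\ref{c:harpaz} is false, and to measure how badly it fails. Let us call $X$ \textbf{admissible} if it is geometrically simply connected, log rationally connected, and split over $k$ itself. It is then split at every place. Our main result is the following.

\begin{thm}[See Theorem~\ref{t:encode} and Corollary~\ref{c:undecidable}]\label{t:A}
Let $k$ be totally real and let $S$ be arbitrary. From a polynomial $f\in\OO_S[y_1,\dots,y_n]$ one can effectively construct a smooth $\OO_S$-scheme $\X$ with admissible generic fiber such that $\X(\A_{k,S})^{\Br(X)}\neq\emptyset$ and
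$$ \X(\OO_S)\ne\emptyset \quad\Longleftrightarrow\quad f \text{ has a zero in } \OO_S^n. $$
In particular Conjecture~\ref{c:harpaz} fails over $\OO_S$, and no algorithm decides the existence of integral points on the schemes to which it applies.
\end{thm}

Thus the conjecture cannot be rescued by replacing the Brauer--Manin obstruction with any computable one. Over $\ZZ$ it already fails in dimension $2$.

\begin{thm}[See \S\ref{ss:surface}]\label{t:B}
The surface in $\A^1\times\PP^2$ given by
$$ u^2+w^2=\big(8(2s+1)^2-1\big)\big(32(2s+1)^2-1\big)z^2 $$
is admissible, and has a smooth model over $\ZZ$ with no integral point and with non-empty integral Brauer--Manin set.
\end{thm}

In both theorems, reciprocity confines the integral points to a region on which some regular function is bounded. This suggests combining the Brauer--Manin obstruction with the \textbf{obstruction at infinity} of Jahnel and Schindler \cite{JS17}, one real component at a time. Say that a subset $\Omega\subseteq X(\RR)$ is obstructed at infinity if there are non-constant $f_1,\dots,f_r\in\QQ[X]$ with $\min_i|f_i|$ bounded on $\Omega$. The integral points in $\Omega$, on any model, then lie on finitely many level sets of the $f_i$. This is the phenomenon behind the log K3 example of \cite{Ha15}, and related obstructions enter the conjectures of Wilsch and Santens on log Fano varieties \cite{Wi22,Sa23}. Our next result shows that this repair is not enough either.

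\begin{thm}[See \S\ref{ss:fourfold}]\label{t:C}
There exist an admissible fourfold $X$ over $\QQ$, smooth models $\X$ and $\X'$ of $X$ over $\ZZ$, and a connected component $\Omega$ of $X(\RR)$ such that:
\begin{enumerate}
\item The set $\X(\ZZ)\cap\Omega$ is Zariski dense. In particular, $\Omega$ is not obstructed at infinity.
\item The set $\X(\ZZ)$ is thin.
\item The set $\X'(\ZZ)$ is empty, although the integral Brauer--Manin set of $\X'$ has a point whose real component lies in $\Omega$.
\end{enumerate}
\end{thm}

These constructions do not work when $k$ has a complex place, and in that case we leave Conjecture~\ref{c:harpaz} open. However, once log Kodaira dimension $0$ is allowed, a different mechanism gives counter-examples over every ring of $S$-integers.

\begin{thm}[See \S\ref{ss:kummer}]\label{t:D}
Let $k$ and $S$ be arbitrary. There is a split, geometrically simply connected variety $X$ over $k$, of dimension $|S|+1$ and log Kodaira dimension $0$, with smooth models $\X$ and $\X'$ such that $\X(\OO_S)$ is Zariski dense, $\X'(\A_{k,S})^{\Br(X)}\neq\emptyset$ and $\X'(\OO_S)=\emptyset$.
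\end{thm}

Let us indicate what we take from earlier work. The reciprocity argument on Ch\^atelet surfaces is that of Iskovskikh \cite{Is71}. Berg \cite{Be17} found failures of the integral Hasse principle without Brauer--Manin obstruction on affine surfaces $x^2-ay^2=P(t)$; the natural boundary of these has conjugate components, which we avoid by keeping the conics projective. The device of placing a prescribed fiber over a base with very few points is due to Poonen \cite{Po09,Po10}. The point here is that the base can be log rationally connected. Reduction theory was used to produce failures of the Hasse principle on Markoff surfaces, which are log K3, in \cite{GS22,LM21,CTWX20}. Theorem~\ref{t:C} transports an argument of this kind to a log rationally connected variety. Theorem~\ref{t:D} adapts to tori an argument of Holmes and Pannekoek \cite{HP15}, who showed that weak approximation with Brauer--Manin obstruction on Kummer varieties would force unbounded ranks of quadratic twists. Simply connected surfaces whose integral points are never dense were constructed by Corvaja and Zannier \cite{CZ10}.

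\section{Preliminaries}

By a \textbf{variety} we mean a smooth, geometrically integral, quasi-projective $k$-scheme. Simple connectedness and log rational connectedness always refer to the base change along an embedding $k\subseteq\CC$. For standard facts on Brauer groups we refer to \cite{CTS21}.

\begin{define}
Let $X\subseteq\ovl X$ be a smooth projective compactification whose boundary $D$ has simple normal crossings. A \textbf{stratum} is a connected component of an intersection of irreducible components of $D_{\ovl k}$. The compactification is \textbf{split} if every stratum is Galois stable and has a $k$-point.
\end{define}

\begin{rem}\label{r:split}
Suppose that $D=\bigcup D_i$, where the $D_i$ are divisors defined over $k$ and each non-empty $D_I=\bigcap_{i\in I}D_i$ is smooth of codimension $|I|$. The strata are then the geometric components of the $D_I$. A component which contains a $k$-point is Galois stable, so it is enough to find a $k$-point on each of them.
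\end{rem}

By a \textbf{conic bundle} we mean a flat proper morphism whose geometric fibers are reduced plane conics, the generic one being smooth.

\begin{lem}\label{l:stable}
A product of admissible varieties is admissible. If $X\to Z$ is a proper morphism of varieties which is birational or a conic bundle, and $Z$ is simply connected and log rationally connected, then so is $X$.
\end{lem}
\begin{proof}
The first claim is clear. For simple connectedness in the second, use the birational invariance of $\pi_1$, or the homotopy exact sequence of a proper flat morphism with reduced connected fibers \cite[Exp.~X]{SGA1}. Now take two general points of $X_\CC$ and join their images by a map $\A^1\to Z_\CC$. In the birational case this map lifts by properness. In the other case the pulled back conic bundle has generic fiber $\PP^1_{\CC(s)}$ by Tsen's theorem. By weak approximation and properness it has a section through the two given points.
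\end{proof}

The next lemma supplies all our integral models.

\begin{lem}\label{l:model}
Let $X$ be a variety, $\W$ an $\OO_S$-scheme and $\phi:X\to\W_k$ a proper morphism. Then $\phi$ extends to a morphism $\X\to\W$, where $\X$ is a smooth model of $X$ such that
$$ \X(\OO_v)=\{P\in X(k_v)\mid \phi(P)\in\W(\OO_v)\} $$
for every $v\notin S$. Consequently $\X(\OO_S)=\{P\in X(k)\mid\phi(P)\in\W(\OO_S)\}$.
\end{lem}
\begin{proof}
Embed $X$ as a closed subscheme of $\PP^r\times\W_k$. Its closure in $\PP^r_\W$ has the required local points by the valuative criterion, and is smooth away from finitely many places. At these places apply the smoothening process of \cite[\S 3.1, Theorem 3]{BLR90}. This is a finite sequence of blow-ups with centers in the special fibers, after which every $\OO_v$-point lies in the smooth locus. Take $\X$ to be this smooth locus.
\end{proof}

\begin{const}\label{c:chatelet}
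Let $d\in k^*$, and let $P\in k[a]$ be a separable quartic whose leading and constant coefficients are non-zero squares. The \textbf{Ch\^atelet surface} $Y_{d,P}$ is obtained by gluing the surfaces
$$ u^2-dw^2=P(a)z^2 \qquad\text{and}\qquad u^2-dw^2=b^4P(1/b)z'^2 $$
in $\A^1\times\PP^2$ along $b=1/a$, $z'=a^2z$. It is smooth and projective, and $a:Y_{d,P}\to\PP^1$ is a conic bundle whose singular fibers lie over the roots of $P$. The fibers over $0$ and $\infty$ are smooth and have $k$-points.
\end{const}

\section{Confining integral points}

\subsection{A surface over $\ZZ$}\label{ss:surface}

Let $Y$ be the Ch\^atelet surface over $\QQ$ with $d=-1$ and
$$ P(a)=(8a^2-1)(32a^2-1), $$
and write $Y_a$ for its fibers. The quaternion class
$$ \cA=(-1,8a^2-1)=(-1,32a^2-1)=(-1,8-a^{-2}) $$
is unramified on $Y$. We begin with two lemmas which will be used again in \S\ref{ss:fourfold}.

\begin{lem}\label{l:interval}
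If $a\in\QQ$ has odd denominator and $Y_a(\QQ)\ne\emptyset$, then $8a^2<1$. On the other hand, $Y_{1/n}(\QQ)\neq\emptyset$ for infinitely many odd integers $n>0$.
\end{lem}
\begin{proof}
Write $a=r/n$ in lowest terms, with $n$ odd. The integers $A=8r^2-n^2$ and $A'=32r^2-n^2$ are odd. A common prime factor divides $24r^2$ and $3n^2$, so it can only be $3$. But $A\equiv-(r^2+n^2)\not\equiv 0 \pmod 3$. Hence $A$ and $A'$ are coprime. As $AA'$ is a sum of two rational squares, every prime congruent to $3$ mod $4$ divides $A$ to an even power, and so $|A|\equiv1\pmod 4$. Since $A\equiv3\pmod4$ we get $A<0$.

For the second claim, the equation $h^2-2l^2=9$ has infinitely many integer solutions, and reduction mod $8$ shows that $l$ is always even. For $n=l^2+9$ we have $n^2-8=(n-1)^2+h^2$ and $n^2-32=(n-2)^2+(2l)^2$.
\end{proof}

\begin{lem}\label{l:brauer}
Let $Z\to\A^n_\QQ$ be a proper birational morphism of varieties, and let $a:Z\to\PP^1$ be a morphism such that $X=Z\times_{\PP^1}Y$ is smooth. Assume that the divisors of zeros $\Delta_1,\Delta_2\subseteq\A^n$ of $8a^2-1$ and $32a^2-1$ are prime divisors. Then $\Br(X)$ is generated by $\Br(\QQ)$ and $\cA$.
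\end{lem}
\begin{proof}
The Brauer group of a smooth conic comes from its ground field. Every class in $\Br(X)$ is therefore the pullback of some $\beta\in\Br(\QQ(\A^n))$. Let $\Delta\subseteq\A^n$ be a prime divisor. The map $Z\to\A^n$ is an isomorphism over the generic point of $\Delta$, and the fiber of $X$ there is a reduced conic. The residue of $\beta$ along $\Delta$ must vanish in the function field of each component of this conic. So it is zero if $\Delta\neq\Delta_1,\Delta_2$, and it is zero or the class of $-1$ otherwise. After subtracting multiples of $(-1,8a^2-1)$ and $(-1,32a^2-1)$, both of which pull back to $\cA$, we obtain an element of $\Br(\A^n_\QQ)=\Br(\QQ)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
The surface in question is $X=Y\setminus Y_\infty$, with $a=2s+1$. It is a conic bundle over $\A^1$ whose boundary is a smooth conic with a rational point, so it is admissible by Lemma~\ref{l:stable}. Let $\X$ be the model given by Lemma~\ref{l:model} for the map $s:X\to\A^1$. At an integral point $a$ would be an odd integer, which Lemma~\ref{l:interval} excludes.

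Now choose $P\in Y_0(\QQ)$. It has $s=-1/2$, and so it is integral at every odd prime. At the prime $2$ replace $P$ by a point of $Y_1(\QQ_2)$; such a point exists because $7\cdot31\equiv1\pmod8$, and it has $s=0$. Since $(-1,7)=(-1,-1)$ in $\Br(\QQ_2)$, this does not change the value of $\cA$. By Lemma~\ref{l:brauer} the resulting integral adelic point is orthogonal to $\Br(X)$.
\end{proof}

\subsection{Totally real fields}

For the rest of this section $k$ is totally real. We now extend the first half of Lemma~\ref{l:interval} so as to bound a function at all the places of $S$ simultaneously.

\begin{prop}\label{p:base}
There exist a projective variety $\ovl B$ and a morphism $\tau:\ovl B\to\PP^1$ with the following properties.
\begin{enumerate}
\item The fibers of $\tau$ over $0$ and $\infty$ are smooth, geometrically connected, and have $k$-points.
\item The variety $B=\tau^{-1}(\A^1)$ is admissible.
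\item There is a smooth model $\B$ of $B$, on which $\tau$ is a regular function, such that $\B(\OO_S)$ is non-empty and $\tau$ vanishes on $\B(\OO_S)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $v\in S$. Since $k_v\ne\CC$, weak approximation provides $c_v,d_v\in k^*$ such that the quaternion class $(d_v,c_v)$ is non-trivial at $v$, while $d_v$ is a square at every other place of $S$. Let $Y^{(v)}$ be the Ch\^atelet surface attached to $d_v$ and
$$ P_v(a)=(a^2+c_v)(a^2+4c_v). $$
Multiplying the $c_v$ by squares, we may assume that the $P_v$ are pairwise coprime. The fiber product $\ovl B$ of the $Y^{(v)}$ over $\PP^1$ is then smooth, and it is a tower of conic bundles. We will take $\tau=a/L$ for a positive integer $L$. Properties (1) and (2) follow from Construction~\ref{c:chatelet} and Lemma~\ref{l:stable}.

Normalize the absolute values so that the product formula holds. For each $v\in S$ choose $C_v$ such that $a^2+c_v$ is a non-zero square in $k_v$ whenever $|a|_v>C_v$. Let $T$ be a finite set of places, disjoint from $S$, such that $6$ and all the $c_v,d_v$ are units outside $S\cup T$. Choose $L$ so divisible that
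\begin{equation}\label{e:L}
\prod_{v\in S}C_v\prod_{w\notin S}|L|_w<1,
\end{equation}
and that $1+a^2/c_v$ is a non-zero square in $k_w$ for all $v\in S$, $w\in T$ and $a\in L\OO_w$. Let $\B$ be the model given by Lemma~\ref{l:model} for $\tau:B\to\A^1$. Every $k$-point of the fiber over $0$ is integral.

Conversely, consider a point of $\B(\OO_S)$, with coordinate $a\in L\OO_S$. Suppose that $|a|_v>C_v$ for some $v\in S$, and put
$$ \beta=(d_v,\,1+a^2/c_v)\in\Br(k). $$
At $v$ this class equals $(d_v,c_v)$ and is non-trivial. At the other places of $S$ its first entry is a square, and at the places of $T$ its second entry is a square. Let $w\notin S\cup T$. If $a^2+c_v$ is a unit at $w$ then $\beta$ is trivial at $w$. If not, then $a^2+4c_v$ is a unit. The fiber of $Y^{(v)}$ over $a$ is then a smooth conic with a $k$-point, so $(d_v,P_v(a))=0$, and again $\beta$ is trivial at $w$. This contradicts the reciprocity law. Hence $|a|_v\le C_v$ for all $v\in S$, and \eqref{e:L} together with the product formula gives $a=0$.
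\end{proof}

\subsection{Undecidability}

We will encode a given equation by removing a subvariety of codimension $2$ from $B^{m+1}\times\PP^N$. This changes neither the fundamental group nor the Brauer group. But over the locus where all the coordinates $\tau$ vanish, which is where the integral points lie, the removed subvariety can be an arbitrary hypersurface.

\begin{thm}\label{t:encode}
Let $f\in\OO_S[y_1,\dots,y_n]$ be non-zero, with $n\geq1$. One can effectively construct a smooth $\OO_S$-scheme $\X$, whose generic fiber $X$ is admissible of dimension $(n+3)(|S|+1)+n+1$, such that $\X(\A_{k,S})^{\Br(X)}\ne\emptyset$, and such that $\X(\OO_S)\neq\emptyset$ if and only if $f$ has a zero in $\OO_S^n$.
\end{thm}

\begin{proof}
We first replace the equation by the complement of a hypersurface. Put $N=n+1$, fix distinct prime numbers $p_1,p_2$ which are not units in $\OO_S$, and let
$$ f'=f\cdot(p_1y_N-1)(p_2y_N-1). $$
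Then $f'$ has a zero in $\OO_v^N$ for every $v\notin S$, and it has a zero in $\OO_S^N$ exactly when $f$ has one in $\OO_S^n$. The equation $u+u'=2$ has finitely many solutions in $S$-units. We may therefore fix a positive integer $M$ such that $u=1$ is the only solution with $u\equiv1\pmod{M\OO_S}$. Let $F(y_0,\dots,y_N)$ be the homogenization of $f'$, let $e$ be its degree, and put
$$ g=y_0\,(y_0^e+MF)(y_0^e-MF), \qquad d=\deg g=2e+1. $$
An $\OO_S$-point of $\PP^N\setminus\{g=0\}$ is a point $y\in\OO_S^N$ at which $1\pm Mf'(y)$ are both units. By the choice of $M$ this means that $f'(y)=0$. Note also that $\PP^N\setminus\{g=0\}$ has $\OO_v$-points for $v\notin S$, and $k_v$-points for $v\in S$.

\medskip
\noindent\textbf{The construction.}
Let $m=N+1$ and $[m]=\{1,\dots,m\}$. On
$$ \ovl V=\ovl B^{\,m+1}\times\PP^N $$
we have the maps $\tau_0,\dots,\tau_m$ to $\PP^1$ and the divisors $D_i=\{\tau_i=\infty\}$. For $I\subseteq[m]$, possibly empty, let $H_I=\{\tau_0=0\}\cap\bigcap_{i\in I}D_i$. This is a smooth variety. Consider
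$$ \Phi=\sum_{J\subseteq[m]}G_J(y)\prod_{j\in J}\tau_j, $$
where the $G_J$ are forms of degree $d$ with
$$ G_\emptyset=g,\qquad G_{[m]}=y_0^d-y_1^d-\dots-y_N^d. $$
We regard $\Phi$ as a section of the pullback of $\OO(1,\dots,1,d)$ from $(\PP^1)^m\times\PP^N$. We claim that for a general choice of the remaining $G_J$ the following hold.
\begin{enumerate}
\item[(a)] For every $I\subseteq[m]$, the section $\Phi$ cuts out a smooth divisor on $H_I$.
\item[(b)] For every $(\tau_1,\dots,\tau_m)\in\CC^m$, the form $\Phi(\tau,\cdot)$ is non-zero.
\end{enumerate}

The multihomogeneous monomials $\prod_{j\in J}\tau_j$ with $J\ne\emptyset,[m]$ vanish simultaneously only at $(0,\dots,0)$ and $(\infty,\dots,\infty)$. Away from the preimages of these two points, (a) is Bertini's theorem. Over $(\infty,\dots,\infty)$ the section $\Phi$ restricts to the non-singular form $G_{[m]}$, so at each of its zeros its differential in the direction of $\PP^N$ is non-zero. The point $(0,\dots,0)$ only concerns $I=\emptyset$. There the maps $\tau_j$ are smooth and $\partial\Phi/\partial\tau_j=G_{\{j\}}$, and $N+1$ general forms have no common zero in $\PP^N$. This proves (a). For (b), we have $\Phi(0,\cdot)=g\ne0$. For a fixed $\tau\ne0$, the vanishing of $\Phi(\tau,\cdot)$ imposes $\binom{N+d}{d}>m$ independent conditions on the $G_J$, so a general choice avoids it for all $\tau$ at once.

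Choose $G_J$ with coefficients in $\OO_S$ satisfying (a) and (b). Both conditions can be tested by elimination, so such a choice can be found by search. The other data $\B,p_1,p_2,M$ depend only on $k$ and $S$. We define
$$ \X=\big(\B^{m+1}\times\PP^N_{\OO_S}\big)\setminus\{\tau_0=\Phi=0\}. $$
This is a smooth $\OO_S$-scheme of the stated relative dimension.

\medskip
\noindent\textbf{The geometry of $X$.}
Let $R\subseteq\ovl V$ be given by $\tau_0=\Phi=0$. By (a) it is smooth of codimension $2$. Hence $X$ is simply connected, and by purity
\begin{equation}\label{e:purity}
\Br(X)=\Br(B^{m+1}\times\PP^N)=\Br(B^{m+1}).
\end{equation}

Let $(b,y)$ and $(b',y')$ be general points of $X_\CC$, so that $\tau_0(b)$ and $\tau_0(b')$ are non-zero. Choose $\gamma:\A^1\to B^{m+1}_\CC$ with $\gamma(0)=b$ and $\gamma(1)=b'$. The polynomial $\tau_0\circ\gamma$ has finitely many zeros $s_1,\dots,s_r$, all different from $0$ and $1$. By (b) and interpolation there is a map $\eta:\A^1\to\PP^N$ with $\eta(0)=y$, $\eta(1)=y'$ and $\Phi(\gamma(s_i),\eta(s_i))\neq0$ for all $i$. Then $(\gamma,\eta)$ maps $\A^1$ into $X_\CC$. So $X$ is log rationally connected.

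Compactify $X$ by blowing up $\ovl V$ along $R$. The center $R$ is disjoint from $D_0$, and by (a) it meets the intersections of the other $D_i$ transversely. So the boundary has simple normal crossings. The intersections of its components are of two kinds. The first are blow-ups, along smooth or empty centers, of intersections of the $D_i$. These are geometrically connected and have $k$-points by Proposition~\ref{p:base}(1). The second are projectivized normal bundles over the $R\cap H_I$. Now $H_I$ is the product of $\PP^N$ with a geometrically connected variety, and the fibers of $R\cap H_I$ over that variety are hypersurfaces or all of $\PP^N$. As $N\geq2$, it follows that $R\cap H_I$ is geometrically connected. It has $k$-points with $\tau_1=\dots=\tau_m=\infty$ and $y=(1:1:0:\dots:0)$. Hence $X$ is split, and so admissible.

\medskip
\noindent\textbf{The points of $\X$.}
All the $\tau_i$ vanish at each point $b$ of the non-empty set $\B(\OO_S)^{m+1}$. The fiber of $\X$ over $b$ is therefore $\PP^N_{\OO_S}\setminus\{g=0\}$. It follows that $\X(\OO_S)\ne\emptyset$ if and only if $f$ has a zero in $\OO_S^n$. In any case this fiber has an $S$-integral adelic point. By \eqref{e:purity} every class in $\Br(X)$ is constant on the fiber, so this adelic point is orthogonal to $\Br(X)$.
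\end{proof}

\begin{cor}\label{c:undecidable}
Conjecture~\ref{c:harpaz} fails for every totally real $k$ and every $S$. For fixed such $k$ and $S$, there is no algorithm which decides whether a smooth $\OO_S$-scheme with admissible generic fiber and non-empty integral Brauer--Manin set has an integral point.
\end{cor}
\begin{proof}
For the first claim take $f=1$. The second follows from the unsolvability of Hilbert's tenth problem over $\OO_S$; see \cite{Ma70} for $\ZZ$, and \cite{KP24} for all infinite finitely generated rings.
\end{proof}

\section{Counter-examples with Zariski dense integral points}

\subsection{A log rationally connected fourfold}\label{ss:fourfold}

In this subsection we prove Theorem~\ref{t:C}. The idea is to apply Lemma~\ref{l:interval} to a rational function on $\A^3$ instead of a regular one. Put
$$ Q=x^2-txy-y^2. $$
We will confine the integral points to the region $|Q|<|t|$. This region is large enough to contain a Zariski dense set of integer points, but its integer points are constrained by the following classical observation on small norms (compare \cite{ACH65}).

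\begin{lem}\label{l:vieta}
If $x,y,t\in\ZZ$ and $|Q|<|t|$, then $Q$ or $-Q$ is a square.
\end{lem}
\begin{proof}
Fix $t$, which is necessarily non-zero. The map $\sigma(x,y)=(tx+y,x)$, with inverse $(x,y)\mapsto(y,x-ty)$, changes the sign of $Q$. We may thus assume that $|x|+|y|$ is minimal in its $\sigma$-orbit, so that $|x-ty|\geq|x|$ and $|tx+y|\geq|y|$. If $txy>0$ then $|ty|\geq2|x|$, and
$$ -Q=y^2+|x|\,(|ty|-|x|)\geq 1+(|ty|-1)\geq|t|. $$
If $txy<0$ then $|tx|\geq2|y|$, and in the same way $Q=x^2+|y|(|tx|-|y|)\geq|t|$. Hence $xy=0$.
\end{proof}

We need a split compactification on which $Q/t$ becomes a morphism.

\begin{const}\label{c:toric}
In the torus $\GG_m^4$ with coordinates $x,y,t,a$, consider the hypersurface
\begin{equation}\label{e:toric}
x^2-y^2-txy-at=0.
\end{equation}
Choose a smooth projective fan refining both the fan of $(\PP^1)^4$ and the normal fan of the Newton polytope of \eqref{e:toric}. Let $\ovl Z$ be the closure of the hypersurface in the associated split toric variety over $\QQ$. It comes with a morphism $(x,y,t,a):\ovl Z\to(\PP^1)^4$. Let $Z$ be the preimage of $\A^3\times\PP^1$. Using the map $a$, we set
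$$ \ovl X=\ovl Z\times_{\PP^1}Y,\qquad X=Z\times_{\PP^1}Y, $$
where $Y$ is the surface of \S\ref{ss:surface}.
\end{const}

\begin{prop}\label{p:fourfold}
The scheme $X$ is an admissible variety of dimension $4$, and $\Br(X)$ is generated by $\Br(\QQ)$ and $\cA$.
\end{prop}
\begin{proof}
The four exponent vectors in \eqref{e:toric} are linearly independent. Hence the polynomial attached to each face of the Newton polytope has smooth or empty zero locus in the torus. By \cite{Kh77}, $\ovl Z$ is then smooth and meets each torus orbit transversely, in the zero locus of the corresponding face polynomial. In particular $\ovl Z\setminus Z$ has simple normal crossings, and its strata are geometric components of intersections of $\ovl Z$ with orbit closures.

Let $C$ be such a stratum and let $O$ be an orbit of minimal dimension which meets $C$. Then $C\cap O$ is closed in $C$ and affine, hence finite. It is also a union of components of the divisor $\ovl Z\cap O$, so $O$ has dimension $1$. The corresponding face is thus an edge, and a coordinate $\chi$ on $O$ is given by one of the six primitive characters
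$$ x/y,\quad x/(ty),\quad y/(tx),\quad x^2/(at),\quad y^2/(at),\quad xy/a. $$
In the first case the equation of $\ovl Z\cap O$ is $\chi^2=1$, and in the others it is $\chi=1$ or $\chi=-1$. So the points of $C\cap O$ are rational. Since the character $a$ is not a power of $\chi$, it takes the value $0$ or $\infty$ on $O$. We have shown that every stratum has a rational point with $a\in\{0,\infty\}$.

The action $\lambda\cdot(x,y,t,a)=(\lambda x,\lambda y,t,\lambda^2a)$ of $\GG_m$ preserves $\ovl Z$ and each stratum. So the restriction of $a$ to $\ovl Z$, or to any stratum, is smooth over $\GG_m$. On the other hand $Y\to\PP^1$ is smooth over $0$ and $\infty$. It follows that $\ovl X$ is smooth, and so is the preimage of each stratum. These preimages are connected, have the expected codimension, and have rational points because $Y_0$ and $Y_\infty$ do. By Remark~\ref{r:split}, $X$ is split.

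The map $Z\to\A^3$ is proper and birational, and $X\to Z$ is a conic bundle. Hence $X$ is admissible by Lemma~\ref{l:stable}. Finally, for $c\neq0$ the polynomial $cQ-t=c(x^2-y^2)-t(cxy+1)$ is absolutely irreducible. So $8Q^2-t^2$ and $32Q^2-t^2$ are irreducible over $\QQ$, and Lemma~\ref{l:brauer} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:C}]
Let $\mathcal P$ be the complement in $\PP^1_\ZZ$ of the point at infinity of the fiber over $2$. Its integral points are the rational numbers with odd denominator. Let $\X$ be the model given by Lemma~\ref{l:model} for the map $(x,y,t,a)$ and $\W=\A^3_\ZZ\times\mathcal P$.

At a point of $\X(\ZZ)$ we have $x,y,t\in\ZZ$ and $Q=at$, and $|a|<1$ by Lemma~\ref{l:interval}. If $t=0$ then $Q=0$, and otherwise Lemma~\ref{l:vieta} applies. Thus
\begin{equation}\label{e:square}
\text{$Q$ or $-Q$ is a square at every point of $\X(\ZZ)$.}
\end{equation}
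The function $Q$ is not a square in $\CC(X)$, because $\CC(x,y,t)$ is algebraically closed in that field. This proves (2).

Let $n$ be one of the odd integers of Lemma~\ref{l:interval}, let $h$ be a positive integer, and put $t=nh^2$. With $\sigma$ as in Lemma~\ref{l:vieta}, the points $(x,y)=\sigma^{2j}(h,0)$ for $j\geq1$ are distinct, have positive coordinates, and satisfy $Q=h^2$. They are therefore dense in the smooth conic which is the fiber of $(t,Q):\A^3\to\A^2$ over $(nh^2,h^2)$. These pairs are dense in $\A^2$, so we obtain a Zariski dense set of points of $Z$. At each of them $a=1/n$. The fiber of $X$ there is $Y_{1/n}\cong\PP^1_\QQ$, and all its rational points belong to $\X(\ZZ)$. Hence $\X(\ZZ)$ is Zariski dense. As $X(\RR)$ has finitely many components, (1) holds for one of them, which we call $\Omega$.

Define $\X'$ in the same way as $\X$, with $\A^3_\ZZ$ replaced by the hypersurface $Q=2+5s$ in $\A^4_\ZZ$. This imposes the single additional condition $Q\equiv2\pmod5$. Neither $2$ nor $-2$ is a square mod $5$, so $\X'(\ZZ)=\emptyset$ by \eqref{e:square}. Take a point of $\X(\ZZ)\cap\Omega$, and replace its $5$-adic component by a $\QQ_5$-point over $(x,y,t,a)=(1,1,-2,-1)$, where $Q=2$. Since $-1$ is a square in $\QQ_5$, such a point exists and $\cA$ vanishes on $X(\QQ_5)$. By Proposition~\ref{p:fourfold} we obtain a point of the integral Brauer--Manin set of $\X'$. This proves (3).
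\end{proof}

\subsection{Kummer varieties of tori}\label{ss:kummer}

We now let $k$ and $S$ be arbitrary. Let $n\geq2$, let $T=\GG_m^n\subseteq(\PP^1)^n$ have coordinates $z_1,\dots,z_n$, and let $\iota$ be the involution $z\mapsto z^{-1}$. Blow up the $2^n$ fixed points of $\iota$ in $(\PP^1)^n$. The involution then fixes exactly the exceptional divisors, so the quotient $\ovl X$ is smooth. Let $X\subseteq\ovl X$ be the open subset corresponding to $T$. The functions $x_i=z_i+z_i^{-1}$ define a proper map $X\to\A^n$.

\begin{prop}\label{p:kummer}
The variety $X$ is split, simply connected and of log Kodaira dimension $0$, and $\Br(X)/\Br(k)$ is finite.
\end{prop}
\begin{proof}
The involution acts freely near the boundary, and exchanges the disjoint divisors $z_i=0$ and $z_i=\infty$. So $D=\ovl X\setminus X$ has simple normal crossings, with components $D_1,\dots,D_n$, and every stratum is the isomorphic image of a coordinate stratum of $(\PP^1)^n$. Thus $X$ is split.

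The space $X(\CC)$ is the quotient of a simply connected manifold, the blow-up of $\CC^n$ along $\frac12\ZZ^n$, by the group $\ZZ^n\rtimes\{\pm1\}$. This group is generated by elements with fixed points, so $X(\CC)$ is simply connected by \cite{Ar68}. The square of the invariant volume form of $T$ descends to a section of $2(K_{\ovl X}+D)$, which vanishes to order $n-2$ along the exceptional divisors. The log Kodaira dimension is therefore non-negative, and it is at most that of $T$, which is $0$.

As $X$ is simply connected and $\ovl X$ is unirational, $\ovl k[X]^*=\ovl k^*$ and $\Pic(X_{\ovl k})$ is free of finite rank. So the algebraic part of $\Br(X)/\Br(k)$ is finite. For the rest, let $D_i^\circ\cong\GG_m^{n-1}$ be the complement in $D_i$ of the other components, and use the Galois equivariant exact sequence
$$ 0\to\Br(\ovl X_{\ovl k})\to\Br(X_{\ovl k})\to\bigoplus_iH^1(D^\circ_{i,\ovl k},\QQ/\ZZ). $$
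The left term is finite because $\ovl X$ is unirational. The right term is a finite sum of copies of $\QQ/\ZZ(-1)$, and so has finitely many Galois invariants.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:D}]
Take $n=|S|+1$, and let $\X$ be the model given by Lemma~\ref{l:model} for the map $(x_1,\dots,x_n)$. Put $\epsilon=2+\sqrt3$. The points $(\epsilon^{j_1},\dots,\epsilon^{j_n})$ with $j_i\geq1$ are Zariski dense in $T$. Their images in $X$ are rational and have $x_i\in\ZZ$. So $\X(\OO_S)$ is Zariski dense.

Fix a prime $\ell>2[k:\QQ]+1$. A point $P\in\X(\OO_S)$ determines a point of $T/\iota$, which lifts to some $z\in T(K)$. Here either $K=k$, or $K/k$ is quadratic and each $z_i$ has norm $1$. Since $z_i^2-x_iz_i+1=0$, the $z_i$ are $S$-units of $K$. Let $\Gamma\subseteq K^*$ be the group they generate. In both cases Dirichlet's unit theorem shows that $\Gamma$ has rank at most $|S|$. By the choice of $\ell$ it has no $\ell$-torsion. Hence
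\begin{equation}\label{e:rank}
\dim_{\FF_\ell}\Gamma/\Gamma^\ell\leq|S|<n.
\end{equation}

By Proposition~\ref{p:kummer} there is a finite set of places $\Sigma\supseteq S$ such that every class in $\Br(X)$ is constant on $\X(\OO_v)$ for $v\notin\Sigma$. Choose distinct primes $p_1,\dots,p_n\equiv1\pmod\ell$ lying below no place of $\Sigma$, and let $g_j\in\ZZ$ be a primitive root mod $p_j$. Impose the congruences
\begin{equation}\label{e:cong}
x_j\equiv g_j+g_j^{-1}\pmod{p_j},\qquad x_i\equiv2\pmod{p_j}\quad(i\neq j).
\end{equation}
These have the form $x_i\equiv r_i\pmod{M}$ with $M=p_1\cdots p_n$ and $r_i\in\ZZ$. We let $\X'$ be the model given by Lemma~\ref{l:model} for the functions $(x_i-r_i)/M$.

Take any point of $\X(\OO_S)$. At the places above $p_j$, replace it by the image of the point of $T$ with $z_j=g_j$ and $z_i=1$ for $i\ne j$. The result lies in $\X'(\A_{k,S})^{\Br(X)}$.

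Finally, suppose that $P\in\X'(\OO_S)\subseteq\X(\OO_S)$, and choose a place of $K$ above each $p_j$. By \eqref{e:cong}, at this place $z_j$ reduces to $g_j^{\pm1}$ and the other $z_i$ reduce to $1$. Reduction therefore maps $\Gamma$ onto $\prod_j\FF_{p_j}^*$, and hence onto $(\ZZ/\ell)^n$. This contradicts \eqref{e:rank}.
\end{proof}

Our log rationally connected counter-examples all use a Brauer class which separates some part of $X(k_v)$ from a boundary stratum, for each $v\in S$. This cannot happen when $X$ is split and $X(k_v)$ is connected. The following case of Conjecture~\ref{c:harpaz} is thus untouched by our results.

\begin{question}
Does Conjecture~\ref{c:harpaz} hold if there is an archimedean place $v$ such that $X$ is split over $k_v$ and $X(k_v)$ is connected? In particular, does it hold whenever $k$ has a complex place?
\end{question}

\end{document}
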